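\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheoremstyle{Style}{.5em}{.5em}{\itshape}{}{\scshape}{\ \textbf{---}}{ }{}
\theoremstyle{Style}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\Rl}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\Ir}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\ee}{\mathfrak e}
\newcommand{\bb}{\mathfrak b}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A mass gap for ALF manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

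\begin{abstract}
A nonflat ALF manifold of dimension $m+1$ with nonnegative Ricci curvature has mass at least $(cmL)^{m-2}$, where $L$ is the length of the circles at infinity and $c>0$ is a numerical constant. In dimension four the mass is also at least $kL/4\pi$, where $k$ is the degree of the fibration at infinity. Both bounds are optimal up to the numerical constants. No spin structure, symmetry or topological condition is assumed.
\end{abstract}

\maketitle

\section*{Introduction.}

An asymptotically Euclidean manifold has no preferred unit of length. Rescaling makes its mass as small as one likes, so the positive mass theorem \cite{SY,Wit} cannot say how large a nonzero mass must be. An ALF manifold, which looks at infinity like a circle bundle over a Euclidean base, does have a unit: the length $L$ of the circles. In the classical Ricci flat examples, the mass is tied to this length. For instance, the Euclidean Schwarzschild metric
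$$
g=\frac{dr^2}{1-(\gamma/r)^{m-2}}+r^2g_{\Sph^{m-1}}+\Big(1-(\gamma/r)^{m-2}\Big)dt^2
$$
is smooth on $\Rl^2\times\Sph^{m-1}$ only if $t$ has period $L=4\pi\gamma/(m-2)$. We will show that nonnegative Ricci curvature always forces a lower bound of this size.

We follow the setting of V. Minerbe \cite{Min}. Let $\pi:\XX\to\Rl^m\setminus\mathbb B^m$, $m\geq3$, be a principal circle bundle, let $\xi_1,\dots,\xi_m$ be the coordinates of the base and put $r=|\xi|$. Let $T$ generate the circle action with period $L$, and let $\eta$ be an invariant one-form with $\eta(T)=1$. Its curvature $d\eta=\pi^*\omega$ is required to satisfy $\omega=\OO(r^{1-m})$ and $D\omega=\OO(r^{-m})$. The model metric is $h=d\xi^2+\eta^2$. We call a smooth, complete, connected manifold $(M^{m+1},g)$ \emph{ALF} if the complement of a compact set is identified with $\XX$ and
\begin{equation}\label{decay}
g-h=\OO(r^{-q}),\qquad\nabla^hg=\OO(r^{-q-1})\qquad\text{for some }q>\frac{m-2}2 .
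\end{equation}
Its (Gauss--Bonnet) mass is
\begin{equation}\label{mass}
\mu=-\frac1{\omega_mL}\limsup_{R\to\infty}\int_{\{r=R\}}*_h\Big(\Div_hg+d\Tr_hg-\frac12\,d\,g(T,T)\Big),
\end{equation}
where $\omega_m=\vol\Sph^{m-1}$ and $\Div_h=-\Tr_h\nabla^h$. When $m=3$, the \emph{degree} of the end is the integer $k\geq0$ given by $|\int_{\Sph^2}\omega|=kL$.

The main theorem of \cite{Min} assumes $\Ric\geq0$, $q=m-2$ and a matching decay of the second derivatives. It states that $\mu\geq0$, with equality only for $\Rl^m\times\Sph^1$. We replace this alternative by a gap.

\begin{thm}\label{gap}
There is a numerical constant $c>0$ with the following property. Let $(M^{m+1},g)$, $m\geq3$, be an ALF manifold with nonnegative Ricci curvature. Then either $(M,g)$ is the standard $\Rl^m\times\Sph^1$, or
$$
\mu\geq(c\,m\,L)^{m-2}.
$$
\end{thm}

The Schwarzschild metric has mass $\frac m2\big(\frac{(m-2)L}{4\pi}\big)^{m-2}$. Hence the dependence on $L$ and on the dimension is the right one, and only the value of $c$ can be improved. In dimension four, a nontrivial fibration raises the gap.

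\begin{thm}\label{degree}
Let $(M^4,g)$ be an ALF manifold with nonnegative Ricci curvature, whose end has degree $k$. Then
$$
\mu\geq\frac{kL}{4\pi}.
$$
\end{thm}

The multi-Taub-NUT metrics have mass $3kL/8\pi$, so this is two thirds of the best bound one can hope for. The question which motivated \cite{Min}, namely how close a nonflat metric can be to its model, also receives a quantitative answer.

\begin{cor}\label{czero}
There is a numerical constant $c>0$ such that every nonflat ALF manifold with nonnegative Ricci curvature satisfies
$$
\limsup_{r\to\infty}\,r^{m-2}|g-h|\geq(c\,m\,L)^{m-2}.
$$
\end{cor}

Work subsequent to \cite{Min} has mostly dealt with scalar curvature, where extra hypotheses are needed because the mass can be negative. The mass is nonnegative under topological conditions on the end \cite{LSZ,CLSZ,KW}, and there are spinorial inequalities \cite{HR,KO,Dai} and a sharp comparison theorem for toric four-manifolds \cite{AKK}. The closest result to Theorem \ref{degree} is due to M. Khuri and J. Wang \cite[Theorem 1.7]{KW}. They assume nonnegative scalar curvature and an isometric circle action which is free outside finitely many points, and they bound the ADM-type mass below by one eighth of its multi-Taub-NUT value. For toric metrics satisfying a condition on the weights, X. Dai obtains the sharp degree bound \cite[Theorem 1.3]{Dai}. Our curvature assumption is stronger than theirs, but we need no symmetry and no spin structure. We know of no earlier positive lower bound in terms of $L$ alone for general nonflat ALF metrics, even Ricci flat ones.

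It is natural to conjecture that the Schwarzschild and multi-Taub-NUT values are the exact lower bounds; for the degree, compare \cite{KW} and the question raised in \cite{KO}. We do not prove this.

As in \cite{Min}, the mass is the $L^2$ norm of the Hessian of a harmonic map $x:M\to\Rl^m$, plus a Ricci term. We study the fibers of $x$ through the one-form $\theta=*(dx_1\wedge\dots\wedge dx_m)$. Theorem \ref{degree} comes from a Chern--Simons form built on $\theta$. For Theorem \ref{gap}, we show that a small mass allows one to extend the angle function of the circles at infinity to all of $M$, which forces flatness. Several ideas are borrowed. The use of harmonic maps with small Hessian and of the segment inequality is due to Cheeger and Colding \cite{CC}. Flows of almost parallel divergence free fields appear in \cite{KaW}, and their commutator with the heat semigroup in \cite{AT}. Proposition \ref{flow} is modelled on the clearing-out lemmas for harmonic map and Ginzburg--Landau flows \cite{CS,BOS}. We avoid compactness arguments, since they would lose the dependence on $m$.

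Section 1 expresses the mass as an energy, and section 2 proves Theorem \ref{degree}. Section 3 describes the fibers of $x$ when the mass is small, and section 4 proves Theorem \ref{gap} and its corollary. Section 5 compares the bounds with examples. Throughout, $(M,g)$ is an ALF manifold with $\Ric\geq0$, and $\Delta=\dv\nabla$.

\section{The mass as an energy.}

The next proposition is essentially in \cite{Min}; see also \cite{CLSZ}. We give a proof because (\ref{decay}) is weaker than the decay assumed there.

\begin{prop}\label{harm}
After decreasing $q$, while keeping $q>\frac{m-2}2$, there is a harmonic map $x=(x_1,\dots,x_m):M\to\Rl^m$ such that:
\begin{enumerate}
\item[(i)] $x-\xi=\OO(r^{1-q})$, $dx-d\xi=\OO(r^{-q})$ and $\int_{R\leq r\leq2R}|\nabla dx|^2=\OO(R^{m-2-2q})$;
\item[(ii)] $x$ is proper and $1$-Lipschitz;
\item[(iii)] the upper limit in (\ref{mass}) is a limit, and
$$
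\omega_mL\,\mu=\EE:=\int_M\ee\ \in[0,+\infty],\qquad\ee:=|\nabla dx|^2+\sum_i\Ric(\nabla x_i,\nabla x_i).
$$
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $q<m-2$, that $q$ is not an integer, and that (\ref{decay}) holds for a slightly larger exponent $q_0\leq m-2$. Extend $r$ and the $\xi_i$ to $M$. Since $\nabla^hd\xi_i=\OO(r^{1-m})$, we have $\nabla d\xi_i=\OO(r^{-q_0-1})$.

We use \cite[Corollary 2.13]{Min}, which only requires (\ref{decay}) with a positive exponent. It says that if $\delta>2-\frac m2$ and $\delta-\frac m2\notin\mathbb N$, then any $f$ with $(1+r)^{2-\delta}f\in L^2$ is the Laplacian of some $v$ with $(1+r)^{-\delta}v\in L^2$. Taking $\delta=\frac m2+1-q$, we solve $\Delta v_i=-\Delta\xi_i$ and put $x_i=\xi_i+v_i$.

Over a ball of radius $R/2$ centered on $\{|\xi|=R\}$, the radial gauge gives $\eta=dt+A$ with $|A|+R|DA|=\OO(R^{2-m})$. Unwrap the circles and rescale by $R$. The metric becomes $C^1$ close to the Euclidean one, and interior $W^{2,p}$ estimates give (i). For a unit vector $a\in\Rl^m$, the function $|d(a\cdot x)|^2$ is subharmonic by the Bochner formula and tends to $1$ at infinity. This gives (ii).

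For vector fields $Y,Z$, let $\beta(Y,Z)=\nabla_YZ-(\dv Z)Y$. Then
$$
\dv\beta(Y,Y)=\Tr(\nabla Y\circ\nabla Y)-(\dv Y)^2+\Ric(Y,Y).
$$
Moreover $\beta(Y,Z)-\beta(Z,Y)$ is the divergence of a bivector, so it has no flux through closed hypersurfaces. Take $Y_i=\nabla\xi_i$ and $Z_i=\nabla v_i$. Then $\int_{r\leq R}\ee$ is the flux through $\{r=R\}$ of
$$
\sum_i\beta(Y_i,Y_i)+2\beta(Z_i,Y_i)+\beta(Z_i,Z_i).
$$
By (i), there are radii $R_j\to\infty$ such that
\begin{equation}\label{radii}
\int_{\{r=R_j\}}|\nabla dx|^2=\OO(R_j^{m-3-2q}).
\end{equation}
At these radii, the last two terms have flux $\OO(R_j^{m-2-2q})$, which tends to zero. The divergence of the first term is the sum of a nonnegative function and an integrable one. Its flux thus has a limit as $R\to\infty$, and this limit must be $\EE$.

Finally, put $\kappa=g-h$. Up to $\OO(r^{-2q-1})$, we have
$$
d\sum_i|d\xi_i|^2=-d\big(\Tr_h\kappa-\kappa(T,T)\big),\qquad
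\Delta\xi_i=\Big(\Div_h\kappa+\frac12d\Tr_h\kappa\Big)(\nabla^h\xi_i).
$$
Since $\beta(Y_i,Y_i)=\frac12\nabla|d\xi_i|^2-(\Delta\xi_i)\nabla\xi_i$, we obtain (iii).
\end{proof}

\begin{rem*}
As the volume growth has order $m$, harmonic functions of linear growth form a space of dimension at most $m+1$ \cite{LT}. So $x$ is determined by $g$ up to a rigid motion, while $L$ can be read from the volume growth. Hence $\mu$ is a Riemannian invariant, with no integrability assumption on $\Ric$.
\end{rem*}

From now on we assume $\EE<\infty$, for otherwise both theorems are trivial.

\begin{lem}\label{topo}
The manifold $M$ is orientable. If the fibers of $\pi$ have infinite order in $\pi_1(M)$, then $(M,g)$ is the standard $\Rl^m\times\Sph^1$.
\end{lem}

\begin{proof}
The end is orientable. If $M$ were not, its orientation cover would have two ends. By \cite{CG} it would be the product of $\Rl$ and a compact manifold, contradicting the volume growth.

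If the fibers have infinite order, the bundle is trivial. Integrating $\omega$ radially, we can write $\eta=dt+A$ with $A\to0$. The universal cover of $M$ then contains a copy of $(\Rl^m\setminus\mathbb B^m)\times\Rl$ on which the metric tends to $d\xi^2+dt^2$ as $r\to\infty$. Its asymptotic volume ratio is therefore at least $1$, and it is $\Rl^{m+1}$ by the Bishop--Gromov theorem. The $x_i$ lift to Lipschitz harmonic functions, which are affine. So the $dx_i$ are parallel and orthonormal, and $M$ splits as $\Rl^m\times\Sph^1$.
\end{proof}

Let $\theta=*(dx_1\wedge\dots\wedge dx_m)$, the orientation being such that $\theta-\eta=\OO(r^{-q})$. We set
$$
X_0=\theta^\sharp,\qquad X_i=\nabla x_i\ \ (1\leq i\leq m),\qquad J=|\theta|,\qquad u=m-|dx|^2 .
$$
The fields $X_0,\dots,X_m$ are divergence free and have length at most $1$, and $X_0$ is tangent to the fibers of $x$. If $\sigma_i\in[0,1]$ are the singular values of $dx$, then $J=\prod\sigma_i$ and $u=\sum(1-\sigma_i^2)$. Therefore
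\begin{equation}\label{frame}
1-J^2\leq u,\qquad0\leq g-\sum_{a=0}^mX_a^\flat\otimes X_a^\flat\leq u\,g,\qquad|\nabla X_a|^2\leq m|\nabla dx|^2 .
\end{equation}
The Bochner formula reads $\Delta u=-2\ee$.

\section{The mass and the degree.}

In this section $m=3$. Let $G=(g(X_i,X_j))_{1\leq i,j\leq3}$ and consider the smooth three-form
$$
\Xi=\frac8{\det(I+G)}\,\theta\wedge d\theta .
$$

\begin{lem}\label{alg}
We have $|d\Xi|\leq|\nabla dx|^2$.
\end{lem}

\begin{proof}
The form $\Xi$ vanishes where $J=0$, so by continuity it suffices to work at a point where $J>0$. Put $e^0=\theta/J$. After a rotation of $\Rl^3$, there is an orthonormal coframe $(e^0,e^1,e^2,e^3)$ with $dx_i=\sigma_ie^i$ at this point. Write $H^i=\nabla dx_i$ and
$$
w_j=\frac{2\sigma_j^2}{1+\sigma_j^2}\in(0,1],\qquad a_j=\frac1{1+\sigma_j^2}=1-\frac{w_j}2 .
$$
Then $\Xi=w\,e^0\wedge de^0$, where $w=8\det G/\det(I+G)=w_1w_2w_3$. Differentiating $g(e^0,dx_i)=0$ gives $g(\nabla_ae^0,e^i)=-H^i_{0a}/\sigma_i$. Hence, summing over cyclic permutations,
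$$
de^0=\sum_{\rm cyc}\Big(b_1\,e^2\wedge e^3-\frac{H^1_{00}}{\sigma_1}\,e^0\wedge e^1\Big),\qquad b_1=\frac{H^2_{03}}{\sigma_2}-\frac{H^3_{02}}{\sigma_3}.
$$
Also $\partial_i\log w=2\sum_ja_jH^j_{ij}/\sigma_j$. It follows that
$$
d\Xi=-2w\sum_ib_ic_i\;e^0\wedge e^1\wedge e^2\wedge e^3,\qquad c_i=\frac{H^i_{00}}{\sigma_i}+\sum_ja_j\frac{H^j_{ij}}{\sigma_j}.
$$
Define
$$
B_1^2=2(H^2_{03})^2+2(H^3_{02})^2,\qquad C_1^2=\sum_{a=0}^3(H^1_{aa})^2+2(H^2_{12})^2+2(H^3_{13})^2,
$$
and $B_i,C_i\geq0$ cyclically. These six sums involve disjoint sets of entries, so $\sum(B_i^2+C_i^2)\leq|\nabla dx|^2$. It is thus enough to prove $|wb_1c_1|\leq B_1C_1$.

The tensor $H^1$ is trace free, and the trace free part of $(1,a_1,0,0)$ has squared norm $p(a_1)/4$, where $p(a)=3a^2-2a+3$. The Cauchy--Schwarz inequality and the identity $w_j\sigma_j^{-2}=2a_j$ give
\begin{align*}
wb_1^2&\leq\frac w2(\sigma_2^{-2}+\sigma_3^{-2})B_1^2=w_1(w_2+w_3-w_2w_3)B_1^2\leq w_1B_1^2,\\
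w_1\,wc_1^2&\leq\Big[w_2w_3\,a_1(1-a_1)p(a_1)+w_1^2(w_3a_2^3+w_2a_3^3)\Big]C_1^2 .
\end{align*}
With $z=2a_1-1\in[0,1]$, we have
$$
16\,a_1(1-a_1)p(a_1)=(1-z^2)(3z^2+2z+11)\leq11+2z-8z^2\leq12 .
$$
By convexity, $a_j^3\leq1-\frac78w_j$. So the bracket is at most $w_2+w_3-w_2w_3\leq1$. Multiplying the two inequalities, we get $(wb_1c_1)^2\leq B_1^2C_1^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}]
On $\Sigma_j=\{r=R_j\}$, Stokes' formula gives
$$
\int_{\Sigma_j}\theta\wedge d\theta=\int_{\Sigma_j}\eta\wedge d\eta+\int_{\Sigma_j}(\theta-\eta)\wedge(d\theta+d\eta).
$$
The first integral on the right is $\pm kL^2$. By (\ref{radii}), $\int_{\Sigma_j}|d\theta|=\OO(R_j^{1-q})$. Since $\theta-\eta$ and $G-I$ are $\OO(r^{-q})$ with $q>\frac12$, we get $\int_{\Sigma_j}\Xi\to\pm kL^2$. By Lemma \ref{alg}, $kL^2\leq\EE=4\pi L\mu$.
\end{proof}

\section{Analysis along the fibers.}

We return to an arbitrary $m\geq3$ and rescale so that $L=2\pi$. The letters $C,c$ denote positive \emph{numerical} constants, independent of $m$ and $M$, which may change from line to line. We fix a large number $\Lambda$, on which these constants do not depend either. In sections 3 and 4 we assume
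\begin{equation}\label{small}
\EE\leq e^{-\tau}\tau^{\frac{m-2}2},\qquad\text{where }\tau=\Lambda m,
\end{equation}
and we put $\epsilon=e^{-\tau/2}$. Each statement holds as soon as $\Lambda$ exceeds some numerical constant. There are finitely many statements, so one numerical value of $\Lambda$ serves for all.

\subsection{Standard estimates.}

We recall some consequences of $\Ric\geq0$ in dimension $m+1$. The segment inequality \cite[Theorem 2.11]{CC} says that, for $F\geq0$ and $A,A'\subset B(p,R)$,
\begin{equation}\label{segment}
\int_{A\times A'}\Big(\int_{[z,z']}F\Big)\,dz\,dz'\leq C^mR\,(\vol A+\vol A')\int_{B(p,2R)}F,
\end{equation}
where $[z,z']$ is a minimizing geodesic. It implies the Poincar\'e inequality
\begin{equation}\label{poincare}
\inf_a\int_{B(p,R)}|f-a|^2\leq C^mR^2\int_{B(p,2R)}|df|^2 .
\end{equation}
The heat semigroup $P_t=e^{t\Delta}$ preserves constants, and bounded subsolutions of the heat equation obey the maximum principle. For bounded real or complex $f$, we have \cite{BGL}
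\begin{equation}\label{bakry}
|dP_tf|^2\leq P_t|df|^2,\qquad2t|dP_tf|^2\leq P_t|f|^2-|P_tf|^2\leq2tP_t|df|^2 .
\end{equation}
Let $H_t$ be the heat kernel. Integrating the Harnack inequality of Li and Yau \cite{LY},
$$
H_t(p,z)\leq2^{\frac{m+1}2}e^{d(p,p')^2/4t}H_{2t}(p',z),
$$
over $p'\in B(p,\sqrt{mt})$, we get
\begin{equation}\label{kernel}
H_t(p,z)\leq\frac{C^m}{\vol B(p,\sqrt{mt})}.
\end{equation}
Comparison with the Euclidean heat kernel \cite{CY} gives
\begin{equation}\label{tail}
\int d(p,\cdot)^2H_t(p,\cdot)\leq2(m+1)t,\qquad\int_{M\setminus B(p,R)}H_t(p,\cdot)\leq C^me^{-R^2/8t}.
\end{equation}

\subsection{The length of the fibers.}

By Sard's theorem, almost every fiber $x^{-1}(y)$ is a finite union of closed orbits of $X_0$. Let $d\ell$ be the arclength on such a fiber, so that $d\ell/J$ is the time of the flow. Put
$$
\rho(y)=\int_{x^{-1}(y)}\frac{d\ell}J,\qquad\lambda(y)=\int_{x^{-1}(y)}J^4\,\frac{d\ell}J .
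$$
Thus $\rho(y)$ is the sum of the periods. By the coarea formula, $\rho\,dy$ and $\lambda\,dy$ are the images under $x$ of $\mathbf 1_{\{J>0\}}\vol$ and $J^4\vol$.

\begin{lem}\label{length}
For every $y\in\Rl^m$,
$$
\int_{\Rl^m}\frac{\big(\sqrt{\lambda(y')}-\sqrt{2\pi}\big)^2}{|y'-y|^2}\,dy'\leq C\EE .
$$
Consequently, $\vol x^{-1}\big(B(y,\sqrt{ms})\big)\geq c^ms^{m/2}$ for all $s\geq\tau$.
\end{lem}

\begin{proof}
We have $J^4\vol=\pm J^2\theta\wedge dx_1\wedge\dots\wedge dx_m$. For $\varphi\in C_c^\infty(\Rl^m)$, Stokes' formula gives
$$
\int\lambda\,\partial_i\varphi=\pm\int_M\varphi(x)\,d(J^2\theta)\wedge dx_1\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_m .
$$
Since $|d(J^2\theta)|\leq4J^2|\nabla\theta|$, the function $\lambda$ is in $W^{1,1}_{loc}$ and
$$
|\partial_i\lambda|\leq4\int_{x^{-1}(\cdot)}J^2|\nabla\theta|\frac{d\ell}J\leq4\sqrt\lambda\,\Big(\int_{x^{-1}(\cdot)}|\nabla\theta|^2\frac{d\ell}J\Big)^{1/2}.
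$$
Hence $\int|\nabla\sqrt\lambda|^2\leq4m^2\EE$. By Hardy's inequality, whose constant is $4/(m-2)^2$, the first claim holds with some constant $a\geq0$ in place of $\sqrt{2\pi}$. The mean of $\lambda$ over $B(0,R)$ then tends to $a^2$ as $R\to\infty$. By Proposition \ref{harm}(i) it tends to $2\pi$.

For the second claim, integrate $\lambda\geq\pi-(\sqrt\lambda-\sqrt{2\pi})^2$ over $B(y,\sqrt{ms})$. This ball has volume at least $c^ms^{m/2}$, while $ms\,\EE\leq me^{-\tau}s^{m/2}$ by (\ref{small}).
\end{proof}

To pass from preimages of balls to metric balls, we need a bound on the diameter of the fibers. We say that a number $t\geq\tau$ is \emph{admissible} if, for all $R\geq100\sqrt{mt}$ and all $p,p'\in M$,
\begin{equation}\label{adm}
|x(p)-x(p')|\leq R\quad\Longrightarrow\quad d(p,p')\leq2R .
\end{equation}
Let $\Gamma_s(y)=(4\pi s)^{-m/2}e^{-|y|^2/4s}$.

\begin{lem}\label{volume}
Let $t$ be admissible. Then $\vol B(p,\sqrt{ms})\geq c^ms^{m/2}$ for all $p$ and all $s\geq t$. Any bounded integrable function $W\geq0$ on $M$ satisfies
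\begin{equation}\label{uW}
\int_MuW\leq C^me^{-\tau}\Big(t^{m/2}\sup W+\int_MW\Big).
\end{equation}
Moreover, for $y\in\Rl^m$ and $s\in[t,4t]$, the three quantities
$$
\int_Mu\,\Gamma_s(x-y),\qquad\Big|\int_M\Gamma_s(x-y)-2\pi\Big|,\qquad\int_{\Rl^m}|\rho-2\pi|\,\Gamma_s(\cdot-y)
$$
are at most $C^m\epsilon$.
\end{lem}

\begin{proof}
By (\ref{adm}), the ball $B(p,201\sqrt{ms})$ contains $x^{-1}(B(x(p),\sqrt{ms}))$. The volume bound follows from Lemma \ref{length} and the Bishop--Gromov inequality. By (\ref{kernel}), $H_s\leq C^ms^{-m/2}$ for $s\geq t$.

The function $u\geq0$ is superharmonic and tends to zero at infinity. So it is the Green potential of $2\ee$, that is, $u=2\int_0^\infty P_s\ee\,ds$. Therefore
$$
\int uW=2\int_0^\infty\!\!\int_M\ee\,P_sW\,ds\leq2\EE\Big(t\sup W+C^mt^{1-\frac m2}\int W\Big),
$$
and (\ref{small}) gives (\ref{uW}).

Take $W=\Gamma_s(x-y)$. Since $|y'|^2\Gamma_s(y')\leq Cs^{1-m/2}$, Lemma \ref{length} gives
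$$
\int(\sqrt\lambda-\sqrt{2\pi})^2\,\Gamma_s(\cdot-y)\leq Ce^{-\tau},\quad\text{hence}\quad\int|\lambda-2\pi|\,\Gamma_s(\cdot-y)\leq C\epsilon .
$$
As $1-J^4\leq2u$, we also have
$$
\int\lambda\,\Gamma_s(\cdot-y)\leq\int\rho\,\Gamma_s(\cdot-y)\leq\int W\leq\int\lambda\,\Gamma_s(\cdot-y)+2\int uW .
$$
Together with (\ref{uW}), this first gives $\int W\leq C$. The three estimates follow, since $\rho\geq\lambda$.
\end{proof}

\subsection{A spectral gap along the fibers.}

Fix an admissible $t$ and a point $y\in\Rl^m$. For $s\in[0,t]$, put
$$
W_s=\frac1{2\pi}\Gamma_{2t-s}(x-y),\qquad\av F_s=\int_MF\,W_s .
$$
This weight is constant on the fibers of $x$, and it almost solves the backward heat equation. Indeed, $x$ being harmonic,
$$
2\pi(\partial_s+\Delta)W_s=\sum_{i,j}\big(g(X_i,X_j)-\delta_{ij}\big)(\partial_{ij}\Gamma_{2t-s})(x-y).
$$
The operator norm of $D^2\Gamma_\sigma$ and the quotient $|D\Gamma_\sigma|^2/\Gamma_\sigma$ are at most $C^m\Gamma_{2\sigma}/\sigma$. So Lemma \ref{volume}, (\ref{frame}) and (\ref{small}) yield
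\begin{equation}\label{weight}
\int|(\partial_s+\Delta)W_s|\leq\frac{C^m\epsilon}t,\qquad\int\frac{|dW_s|^2}{W_s}\leq\frac{C^m}t,\qquad\av{|\nabla X_a|^2}_s\leq\frac{m\epsilon^2}t .
\end{equation}

\begin{lem}\label{heat}
Let $f$ be a bounded $K$-Lipschitz function. Put $f_s=P_sf$ and $f_s^a=X_a\cdot f_s$ for $0\leq a\leq m$. Then, for $s\in(0,t]$,
\begin{align}
\frac d{ds}\av{(f^a_s)^2}_s&\leq-2(1-\epsilon)\av{|df^a_s|^2}_s+\frac{C^mK^2\epsilon}t,\label{h1}\\
\av{(f^0_s)^2}_s&\leq\av{(X_0\cdot f^0_s)^2}_s+C^mK^2\epsilon,\label{h2}\\
\av{(f^0_t)^2}_t&\leq C^mK^2\epsilon .\label{h3}
\end{align}
The first inequality is meant in integrated form, and may be integrated from $s=0$.
\end{lem}

\begin{proof}
By (\ref{bakry}), $|df_s|\leq K$. Let $S$ be the symmetric part of $\nabla X_a$. Since $\dv X_a=0$, we have $2\dv S=\Delta X_a+\Ric(X_a)$, with the rough Laplacian. The Bochner formula then gives
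$$
\Delta(X_a\cdot f_s)=X_a\cdot\Delta f_s+2\dv(S\nabla f_s).
$$
So $\varphi=f^a_s$ satisfies
$$
\frac d{ds}\int\varphi^2W_s=\int\varphi^2(\partial_s+\Delta)W_s-2\int|d\varphi|^2W_s+4\int S\big(\nabla f_s,\nabla(\varphi W_s)\big).
$$
The last term is at most
$$
2\epsilon\av{|d\varphi|^2}_s+\frac{2K^2}\epsilon\av{|S|^2}_s+4K^2\int|S||dW_s| ,
$$
and (\ref{h1}) follows from (\ref{weight}). To justify the computation, one multiplies $W_s$ by a cutoff function of $|x|/R$, integrates in $s$, and lets $R\to\infty$. The additional terms tend to zero because $\varphi$ is bounded, $S\in L^2$ and $W_s$ is Gaussian. The inequality extends to $s=0$ because $f_s\to f$ in $H^1_{loc}$.

Now let $\varphi=f^0_s$. On a regular fiber, each orbit of $X_0$ has period at most $\rho$, and $\varphi$ has mean zero on it because it is a derivative along the flow. Wirtinger's inequality and $|\varphi|\leq K$ give
$$
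\int_{\rm fiber}(X_0\cdot\varphi)^2\frac{d\ell}J\geq\Big(\frac{2\pi}\rho\Big)^2\int_{\rm fiber}\varphi^2\frac{d\ell}J\geq\int_{\rm fiber}\varphi^2\frac{d\ell}J-2K^2(\rho-2\pi)_+ .
$$
Integrate this against $\Gamma_{2t-s}(\cdot-y)$. As $\varphi=0$ where $J=0$, Lemma \ref{volume} gives (\ref{h2}). Finally, (\ref{h1}) and (\ref{h2}) show that $I(s)=\av{(f^0_s)^2}_s$ satisfies $I'\leq-I+C^mK^2\epsilon$. Since $e^{-t}\leq\epsilon$, we get (\ref{h3}).
\end{proof}

\subsection{The diameter of the fibers.}

\begin{prop}\label{diam}
The number $\tau$ is admissible.
\end{prop}

\begin{proof}
Lift straight segments of the base horizontally, and replace their part in a large ball by a path of bounded length. Since $g-h$ and $dx-d\xi$ tend to zero, we find $d(p,p')\leq\frac32|x(p)-x(p')|+C_g$, where $C_g$ depends on $g$. So $4^j\tau$ is admissible for large $j$. It remains to show that if $t\geq4\tau$ is admissible, then so is $t/4$.

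Put $R_0=\sqrt{mt}$. Let $R\in[50R_0,100R_0]$ and $|x(p)-x(p')|\leq R$, so that $d(p,p')\leq200R_0$. Apply Lemma \ref{heat} with $y=x(p)$ to $f=\min(d(p,\cdot),200R_0)$. By (\ref{tail}), $|f_t-f|\leq2R_0$. The function
$$
F=|f^0_t|+u+R_0|\nabla dx|
$$
satisfies $\av F_t\leq C^m\sqrt\epsilon$, by (\ref{h3}), Lemma \ref{volume} and (\ref{weight}). On $B(p,402R_0)$ we have $W_t\geq c^mt^{-m/2}$. Hence (\ref{segment}) and Lemma \ref{volume} provide points $z\in B(p,R_0)$ and $z'\in B(p',R_0)$, joined by a unit speed minimizing geodesic $\gamma$, such that
$$
\int_\gamma F\leq C^m\sqrt\epsilon\,R_0\leq R_0/1000 .
$$
The length of $\gamma$ is at most $202R_0$, and $|(x\circ\gamma)''|\leq|\nabla dx|$. So
$$
\int_\gamma|(x\circ\gamma)'|\leq|x(z')-x(z)|+202R_0\int_\gamma|\nabla dx|\leq R+\frac52R_0 .
$$
By (\ref{frame}), $|df_t(\gamma')|\leq|(x\circ\gamma)'|+|f^0_t|+u$. Thus $f_t(z')-f_t(z)\leq R+3R_0$, and
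$$
d(p,p')=f(p')-f(p)\leq R+9R_0\leq2R .\qedhere
$$
\end{proof}

\section{From a small mass to flatness.}

We keep assumption (\ref{small}) and apply the previous section with $t=\tau$. We put
$$
r_0=100\sqrt{m\tau}=\frac{100\,\tau}{\sqrt\Lambda},\qquad\nu=\tau^{-m/2}\vol .
$$
Call a quantity \emph{moderate} if its absolute value is at most $(C\Lambda)^{Cm}$, and \emph{negligible} if it is at most $(C\Lambda)^{Cm}e^{-c\tau}$. In the second case it is at most $e^{-c\tau/2}$ once $\Lambda$ is large. The number $\tau$ is moderate. Negligible quantities remain so after multiplication by moderate ones and after taking square roots. We write $A\approx B$ if $A-B$ is negligible, and $A\lesssim B$ if $(A-B)_+$ is negligible.

Fix $p\in M$ and take $y=x(p)$ in the definition of $W_s$. On $B(p,\sqrt{m\tau})$ we have $W_0\geq c^m\tau^{-m/2}$. So Lemma \ref{volume} and the Bishop--Gromov inequality show that $\nu(B(p,4\tau))$ and $\nu(B(p,m))^{-1}$ are moderate. By (\ref{uW}), (\ref{small}) and the Cauchy--Schwarz inequality,
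\begin{equation}\label{errors}
\int_{B(p,4\tau)}\big(u+|\nabla dx|\big)\,d\nu\approx0 .
\end{equation}

\begin{lem}\label{local}
Let $s\in[0,\tau]$.
\begin{enumerate}
\item[(i)] For any numerical $\delta>0$, $\av{\mathbf 1_{M\setminus B(p,\delta\tau)}}_s\approx0$.
\item[(ii)] If $F\geq0$ and $\av F_s\approx0$, then $\int_{B(p,\delta\tau)}F\,d\nu\approx0$ for some numerical $\delta>0$.
\item[(iii)] If $\varphi$ is locally Lipschitz, $\sup|\varphi|$ is moderate and $\av{|d\varphi|^2}_s\approx0$, then $\av{|\varphi-a|^2}_s\approx0$ for some moderate constant $a$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $\Lambda$ we have $\delta\tau/2\geq r_0$. By Proposition \ref{diam}, $|x-y|\geq\delta\tau/2$ outside $B(p,\delta\tau)$. There, $\Gamma_\sigma(x-y)\leq C^me^{-\delta^2\tau/64}\Gamma_{2\sigma}(x-y)$ for $\sigma\in[\tau,2\tau]$, which gives (i). Inside this ball, $W_s\geq c^m\tau^{-m/2}e^{-\delta^2\tau/4}$. So if $\av F_s\leq e^{-c_0\tau}$, then (ii) holds with $\delta^2=c_0$. For (iii), apply (ii) to $|d\varphi|^2$, then (\ref{poincare}) on $B(p,\delta\tau/2)$, then (i).
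\end{proof}

\subsection{Local angle functions.}

On $\Rl^m\times\Sph^1$, the cosine of the angle is extremal for Wirtinger's inequality. We first build a substitute for it from a distance function.

\begin{lem}\label{test}
There is a $C\tau$-Lipschitz function $f:M\to[-1,1]$ such that
$$
\av f_0\approx0,\qquad\av{f^2}_0\approx\frac12,\qquad\av{|df|^2}_0\lesssim\frac12,\qquad\av{(X_i\cdot f)^2}_0\approx0\quad(1\leq i\leq m).
$$
\end{lem}

\begin{proof}
By (\ref{segment}) and (\ref{errors}), there is a point $o\in B(p,r_0)$ such that
$$
z\longmapsto u(o)+u(z)+\int_{[o,z]}|\nabla dx|
$$
has negligible $\nu$-integral over $B(p,2\tau)$. By Markov's inequality and Lemma \ref{local}(i), this function is uniformly negligible on a set $\Omega\subset B(p,2\tau)$ with $\av{\mathbf 1_{M\setminus\Omega}}_0\approx0$. We may assume that $\Omega$ avoids the cut locus of $o$. As $x$ is $1$-Lipschitz, we can define
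$$
Q=d(o,\cdot)^2-|x-x(o)|^2\geq0,\qquad D=\sqrt Q .
$$

For $z\in\Omega$, let $\gamma:[0,1]\to M$ be the minimizing geodesic from $o$ to $z$, and put $v_a(s)=g(X_a,\gamma'(s))$. Each $v_a$ has negligible oscillation, and $\int_0^1v_i=x_i(z)-x_i(o)$ for $i\geq1$. By (\ref{frame}), $\sum_av_a(s)^2\approx d(o,z)^2$ for $s\in\{0,1\}$. For these two values of $s$, therefore,
\begin{equation}\label{pyth}
v_i(s)\approx x_i(z)-x_i(o),\qquad|v_0(s)|\approx D(z).
\end{equation}
Using (\ref{frame}) again,
$$
\frac12\nabla Q(z)=\gamma'(1)-\sum_i(x_i(z)-x_i(o))X_i\approx v_0(1)X_0 .
$$
So on $\Omega$ we have
\begin{equation}\label{gradQ}
\frac12|dQ|\lesssim D,\qquad X_i\cdot Q\approx0 .
\end{equation}

We next bound the distribution of $D$. The map $\exp_o$ does not increase volume inside the cut locus. The linear map $\gamma'(0)\mapsto(v_0(0),\dots,v_m(0))$ has Jacobian $J(o)^2\approx1$. By (\ref{pyth}) and $|x(z)-y|\leq2\tau$, the weight $W_0(z)$ equals
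$$
\frac1{2\pi}\Gamma_{2\tau}\big(x(o)-y+(v_1(0),\dots,v_m(0))\big)
$$
up to a factor $\approx1$. If $D(z)$ lies in an interval $\mathcal I$, then $|v_0(0)|$ lies in a negligible neighborhood of $\mathcal I$. Integrate in the variables $v_a(0)$, counting both signs of $v_0(0)$. We find a negligible number $b>0$ such that the probability measure $\mathbf P=\av1_0^{-1}W_0\vol$ satisfies
$$
\mathbf P(D\in\mathcal I)\leq\frac{|\mathcal I|}\pi+b^2\qquad\text{whenever }|\mathcal I|\leq1 .
$$

Let $U$ be uniformly distributed on $[0,1]$ and independent of $D$, and let $\Phi$ be the distribution function of $D+bU$. Then $\Phi(0)=0$, and $\Phi$ is Lipschitz with constant $\frac1\pi+b$. The variable $\Phi(D+bU)$ is uniform on $[0,1]$ and differs from $\Phi(D)$ by at most $b$. Put
$$
f=\chi\cos\pi\Phi(D),
$$
where $\chi:M\to[0,1]$ is $1$-Lipschitz, equals $1$ on $B(p,2\tau)$ and vanishes outside $B(p,3\tau)$. The first two claims follow, and also $\av{\sin^2\pi\Phi(D)}_0\approx\frac12$.

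As a function of $Q$, $\cos\pi\Phi(D)$ has local Lipschitz constant at most
$$
(1+\pi b)\frac{\sin\pi\Phi(D)}{2D}\leq\frac{(1+\pi b)^2}2 .
$$
Since $|dQ|\leq C\tau$ on $B(p,3\tau)$, the function $f$ is $C\tau$-Lipschitz. By (\ref{gradQ}), almost everywhere on $\Omega$ we have $|df|\lesssim\sin\pi\Phi(D)$ and $X_i\cdot f\approx0$. This proves the last two claims.
\end{proof}

\begin{prop}\label{angle}
There is a numerical $\delta>0$ such that, for every $p\in M$, some locally Lipschitz function $\psi_p:M\to\Cx$ satisfies $|\psi_p|\leq1$ and
\begin{equation}\label{psi}
\int_{B(p,\delta\tau)}\Big(|d\psi_p-i\psi_p\theta|^2+1-|\psi_p|^2\Big)d\nu\approx0 .
\end{equation}
\end{prop}

\begin{proof}
We apply Lemma \ref{heat} to the function $f$ of Lemma \ref{test}, whose Lipschitz constant is moderate. For $s\in[0,\tau]$, put
$$
V(s)=\av{f_s^2}_s,\qquad I(s)=\av{(f^0_s)^2}_s,\qquad Z(s)=\av{|df^0_s|^2}_s-I(s).
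$$
By (\ref{h1}), $\av{(f^i_s)^2}_s\approx0$ for $i\geq1$ and all $s$. By (\ref{frame}) and Lemma \ref{volume}, it follows that
\begin{equation}\label{vert}
\av{|df_s|^2}_s\approx I(s).
\end{equation}
The heat equation and (\ref{weight}) then give $\av{f_s}_s\approx0$ and $V'\approx-2I$. By (\ref{h3}), $I(\tau)\approx0$. So (\ref{vert}) and Lemma \ref{local}(iii) show that $V(\tau)\approx0$.

By (\ref{h2}) we have $0\lesssim Z$, and by (\ref{h1}) we have
$$
2(1-\epsilon)Z\lesssim(V-I)'.
$$
Thus $V-I$ is nondecreasing up to a negligible error. But $I(0)\lesssim V(0)$ by Lemma \ref{test}, and $V(\tau)\approx I(\tau)$. Therefore $V\approx I$ on $[0,\tau]$ and $\int_0^\tau Z_+\approx0$. In particular $V'\approx-2V$, so that $V(s)\approx\frac12e^{-2s}$.

Choose $s\in(0,1)$ with $Z(s)\approx0$, and write $\varphi=f^0_s$. By (\ref{h2}) and (\ref{vert}),
$$
\av{|d\varphi|^2}_s\approx\av{(X_0\cdot\varphi)^2}_s\approx\av{\varphi^2}_s\approx\av{|df_s|^2}_s\approx\av{f_s^2}_s\approx\frac12e^{-2s}.
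$$
As $X_0$ is divergence free and $X_0\cdot W_s=0$, we have $\av{f_s\,X_0\cdot\varphi}_s=-\av{\varphi^2}_s$. Hence $\av{(X_0\cdot\varphi+f_s)^2}_s\approx0$. Any function $F$ satisfies $|dF-(X_0\cdot F)\theta|^2\leq|dF|^2-(X_0\cdot F)^2$. Applying this to $f_s$ and to $\varphi$, we obtain
$$
\av{|df_s-\varphi\theta|^2}_s\approx0,\qquad\av{|d\varphi+f_s\theta|^2}_s\approx0 .
$$
So $\psi=e^s(f_s-i\varphi)$ satisfies $\av{|d\psi-i\psi\theta|^2}_s\approx0$ and $\av{|\psi|^2}_s\approx1$, and $\sup|\psi|$ is moderate. Since $\big|d|\psi|\big|\leq|d\psi-i\psi\theta|$, Lemma \ref{local}(iii) gives $\av{(|\psi|-1)^2}_s\approx0$.

Put $\psi_p=\psi/\max(1,|\psi|)$. In polar form, one sees that this truncation does not increase $|d\psi-i\psi\theta|$. We conclude with Lemma \ref{local}(ii).
\end{proof}

We keep this value of $\delta$ until the end of the section.

\begin{lem}\label{unique}
If $d(p,p')\leq4r_0$ and $\psi_p,\psi_{p'}$ are as in Proposition \ref{angle}, there is $\zeta\in\Cx$ with $|\zeta|=1$ and
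$$
\int_{B(p,\delta\tau/4)}|\psi_p-\zeta\psi_{p'}|^2d\nu\approx0 .
$$
\end{lem}

\begin{proof}
We have $|d(\psi_p\bar\psi_{p'})|\leq|d\psi_p-i\psi_p\theta|+|d\psi_{p'}-i\psi_{p'}\theta|$, and $B(p,\delta\tau/2)\subset B(p',\delta\tau)$. By (\ref{psi}) and (\ref{poincare}), $\psi_p\bar\psi_{p'}$ is negligibly close to a constant $a$ in $L^2(B(p,\delta\tau/4),\nu)$. By (\ref{psi}), $|a|\approx1$. Take $\zeta=a/|a|$ and write
$$
\psi_p-\zeta\psi_{p'}=\psi_p(1-|\psi_{p'}|^2)+(\psi_p\bar\psi_{p'}-\zeta)\psi_{p'} .\qedhere
$$
\end{proof}

\subsection{Removing the zeros.}

The functions $\psi_p$ may vanish on a set of small measure. We need to average over a time of order $m$ to make such a set invisible at every point, but the heat flow would then damp $\psi_p$ exponentially. We use instead a flow under which $\log\psi_p$ solves the heat equation wherever this makes sense.

\begin{prop}\label{flow}
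To each Lipschitz function $\psi:M\to\Cx$ with $|\psi|\leq1$, one can associate functions $S_s\psi$, $s\geq0$, jointly continuous on $[0,\infty)\times M$, such that:
\begin{enumerate}
\item[(i)] $S_0\psi=\psi$, and $S_s(\zeta\psi)=\zeta S_s\psi$ for constants $\zeta$ with $|\zeta|=1$;
\item[(ii)] $|S_s\psi-S_s\psi'|^2\leq e^{Cs}P_s|\psi-\psi'|^2$;
\item[(iii)] $|S_s\psi|>\frac12$ at every point where $Ce^{Cs}P_s\bb<1$, with
$$
\bb=\bb(\psi)=(|d\psi|^2-2)_++1-|\psi|^2 .
$$
\end{enumerate}
\end{prop}

\begin{proof}
We work with the metric $100g$, which only changes the unit of time, and keep the function $\bb$ unchanged. Then $|d\psi|^2+1-|\psi|^2\leq\bb+\frac1{50}$.

For $s\leq1$, put $S_s\psi=f_s=P_s\psi$. By (\ref{bakry}),
\begin{equation}\label{start}
|df_s|^2+1-|f_s|^2\leq3P_s\bb+\frac3{50}.
\end{equation}
This proves the statement for $s\leq1$. Note also that $|df_1|\leq1$.

For $s\geq1$, let $S_s\psi=f_s$ solve
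$$
(\partial_s-\Delta)f=N(f,df):=-\chi_1(|f|^2)\,\chi_2(|df|^2)\,\frac{df\cdot df}f ,
$$
where the dot is the complex bilinear extension of the metric. Here $\chi_1,\chi_2$ are fixed smooth functions with values in $[0,1]$. The first equals $1$ on $[\frac14,1]$ and is supported in $[\frac19,4]$. The second equals $1$ on $[0,3]$ and vanishes on $[4,\infty)$. So $N$ and its first derivatives are bounded by a numerical constant.

By (\ref{bakry}), $|dP_sF|\leq s^{-1/2}\sup|F|$. Duhamel's formula and the contraction principle thus give a unique global solution in the class of bounded Lipschitz functions, and it is smooth by parabolic regularity. Uniqueness gives (i). Since $|\bar fN|\leq|df|^2$, the function $|f|^2$ is a subsolution of the heat equation, so $|f|\leq1$. Duhamel's formula on intervals of length at most one then gives $|df|\leq C$. The difference $v$ of two solutions satisfies
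$$
(\partial_s-\Delta)|v|^2\leq-2|dv|^2+C|v|(|v|+|dv|)\leq C|v|^2,
$$
and (ii) follows.

Fix smooth functions $A\geq1$ and $B\geq0$ on the closed unit disc, such that $A(z)=|z|^{-2}$ and $B(z)=-5\log|z|$ for $|z|\geq\frac12$, and $B(z)\geq3$ for $|z|\leq\frac12$. Put
$$
w=A(f)|df|^2+B(f).
$$
Where $w<3$, we have $|f|>\frac12$ and $|df|^2<3$, so both cutoffs equal $1$. There, a local branch of $\log f$ solves the heat equation, and $w=|d\log f|^2-5\operatorname{Re}\log f$. By the Bochner formula, $(\partial_s-\Delta)w\leq0$ on $\{w<3\}$.

At an arbitrary point, $|\nabla(N(f,df))|\leq C(1+|\nabla df|)$ and $|(\partial_s-\Delta)A(f)|+|(\partial_s-\Delta)B(f)|\leq C$. So the Bochner formula gives
$$
(\partial_s-\Delta)w\leq-2|\nabla df|^2+C(1+|\nabla df|)\leq C .
$$
The two cases together show that $(\partial_s-\Delta)w\leq C(w-2)_+$. By the maximum principle,
$$
(w_s-2)_+\leq e^{C(s-1)}P_{s-1}(w_1-2)_+ .
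$$
Where $P_1\bb\leq\frac1{20}$, inequality (\ref{start}) gives $|f_1|^2\geq\frac34$ and $|df_1|^2\leq\frac14$, hence $w_1<2$. As $w_1\leq C$, we get $(w_1-2)_+\leq CP_1\bb$ everywhere. Therefore $(w_s-2)_+\leq Ce^{Cs}P_s\bb$, which proves (iii).
\end{proof}

Let $\chi_p:M\to[0,1]$ be $\frac14$-Lipschitz, equal to $1$ on $B(p,\delta\tau/2)$ and to $0$ outside $B(p,\delta\tau)$. We put
$$
\phi_p=S_m(\chi_p\psi_p).
$$

\begin{cor}\label{nozero}
On $B(p,\delta\tau/8)$, the function $\phi_p$ does not vanish. If $d(p,p')\leq4r_0$, then $\phi_{p'}/\phi_p$ has a continuous logarithm on this ball.
\end{cor}

\begin{proof}
Since $|d(\chi_p\psi_p)|\leq|d\psi_p-i\psi_p\theta|+\frac54$ and $(\frac54)^2<2$, we have
$$
\bb(\chi_p\psi_p)\leq C\big(|d\psi_p-i\psi_p\theta|^2+1-|\psi_p|^2\big)\mathbf 1_{B(p,\delta\tau)}+\mathbf 1_{M\setminus B(p,\delta\tau/2)} .
$$
By (\ref{kernel}), $\tau^{m/2}H_m$ is moderate. By (\ref{tail}), for $z\in B(p,\delta\tau/8)$, the integral of $H_m(z,\cdot)$ outside $B(p,\delta\tau/4)$ is at most $C^me^{-\delta^2\Lambda\tau/512}$. So (\ref{psi}) gives $P_m\bb(z)\approx0$. In the same way, Lemma \ref{unique} gives
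$$
P_m|\chi_p\psi_p-\zeta\chi_{p'}\psi_{p'}|^2(z)\approx0 .
$$
As $e^{Cm}$ is moderate, Proposition \ref{flow} yields $|\phi_p(z)|>\frac12$ and $|\phi_p(z)-\zeta\phi_{p'}(z)|<\frac12$. Thus $\zeta\phi_{p'}/\phi_p$ takes its values in the right half plane.
\end{proof}

\subsection{A global angle function.}

\begin{prop}\label{flat}
If $\Lambda$ is a sufficiently large numerical constant, then (\ref{small}) implies that $(M,g)$ is the standard $\Rl^m\times\Sph^1$.
\end{prop}

\begin{proof}
Let $\{x(p_\alpha)\}$ be a maximal $\frac{r_0}2$-separated subset of $x(M)$. By Lemma \ref{length}, $x(M)$ meets every ball of radius $r_0/100$. So the balls $U_\alpha=B(x(p_\alpha),r_0)$ form a locally finite cover of $\Rl^m$. By Proposition \ref{diam}, $x^{-1}(U_\alpha)\subset B(p_\alpha,3r_0)$, and $d(p_\alpha,p_\beta)\leq4r_0$ whenever $U_\alpha$ meets $U_\beta$. We may assume $20r_0\leq\delta\tau/8$. Write $\phi_\alpha=\phi_{p_\alpha}$.

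For one index $\alpha_0$, with $p_0=p_{\alpha_0}$ very far out in the end, we make a special choice. Near $p_0$, take a fiber coordinate $t\in\Rl/2\pi\Ir$ in the radial gauge. As $p_0$ goes to infinity, $dt-\theta$ tends to zero uniformly on $B(p_0,\delta\tau)$. So we may take $\psi_{p_0}=e^{it}$ on this ball. Then $\bb(\chi_{p_0}\psi_{p_0})$ vanishes on $B(p_0,\delta\tau/2)$ and is at most $1$ elsewhere. By (\ref{tail}) and Proposition \ref{flow}(iii), $S_s(\chi_{p_0}\psi_{p_0})$ has no zero on $B(p_0,\delta\tau/8)$ for any $s\in[0,m]$. Hence $\phi_{\alpha_0}$ has winding number one along the fiber of $\pi$ through $p_0$. This fiber lies in $x^{-1}(U_{\alpha_0})$.

When $U_\alpha$ meets $U_\beta$, Corollary \ref{nozero} provides a logarithm $l_{\alpha\beta}=-l_{\beta\alpha}$ of $\phi_\beta/\phi_\alpha$, defined on a ball which contains $B(p_\alpha,15r_0)\cup B(p_\beta,15r_0)$. When $U_\alpha\cap U_\beta\cap U_\gamma\neq\emptyset$, the function $l_{\alpha\beta}+l_{\beta\gamma}+l_{\gamma\alpha}$ is a constant $n_{\alpha\beta\gamma}\in2\pi i\Ir$ on the connected set $B(p_\alpha,10r_0)$. If four of the $U_\alpha$ meet, the four corresponding constants can be evaluated at one common point. So $n$ is a \v Cech cocycle of the cover $(U_\alpha)$. This cover consists of convex sets and $H^2(\Rl^m,\Ir)=0$, so $n$ is a coboundary. Changing the branches $l_{\alpha\beta}$, we may assume $n=0$.

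Let $(\varrho_\beta)$ be a partition of unity subordinate to $(U_\beta)$, and put $l_\alpha=\sum_\beta\varrho_\beta(x)\,l_{\alpha\beta}$ on $x^{-1}(U_\alpha)$. Then $l_\alpha-l_\beta=l_{\alpha\beta}$ on overlaps. So the functions $\phi_\alpha e^{l_\alpha}$ glue to a continuous map $M\to\Cx\setminus\{0\}$. It has winding number one along a fiber of $\pi$, which therefore has infinite order in $\pi_1(M)$. We conclude with Lemma \ref{topo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
The mass scales as a length to the power $m-2$, so we may assume $L=2\pi$. Fix $\Lambda$ as in Proposition \ref{flat}. If $M$ is not $\Rl^m\times\Sph^1$, then (\ref{small}) fails, that is,
$$
2\pi\omega_m\,\mu>e^{-\Lambda m}(\Lambda m)^{\frac{m-2}2}.
$$
By Stirling's formula, $\omega_m\leq C^mm^{-m/2}$. Since $\Lambda$ is now a numerical constant, we get $\mu\geq c^mm^{m-2}$ with $c<1$. The theorem follows because $m\leq3(m-2)$.
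\end{proof}

\begin{proof}[Proof of Corollary \ref{czero}]
Fix a nonnegative $\chi\in C_c^\infty(1,2)$ with integral one, and put $Y_R=R^{-1}\chi(r/R)\nabla^hr$ and $\kappa=g-h$. Since (\ref{mass}) is a limit, we can average it:
$$
\omega_mL\mu=-\lim_{R\to\infty}\int\Big(\Div_h\kappa+d\Tr_h\kappa-\frac12d\,\kappa(T,T)\Big)(Y_R)\,d\vol_h .
$$
For large $R$, the operator norm of $\nabla^hY_R$ is at most $CR^{-2}$, and the support of $Y_R$ has volume at most $\omega_mL(2R)^m$. An integration by parts gives $\mu\leq C^m\limsup r^{m-2}|\kappa|$. Now apply Theorem \ref{gap}.
\end{proof}

\section{Examples.}

The masses below are computed in \cite[Section 4]{Min}. We express them in terms of $L$.

\subsection{Schwarzschild metrics.}

The metric of the introduction is Ricci flat, with $L=4\pi\gamma/(m-2)$ and
$$
\mu=\frac m2\gamma^{m-2}=\frac m2\Big(\frac{(m-2)L}{4\pi}\Big)^{m-2}.
$$
Let $\mu_m$ be the infimum of $\mu/L^{m-2}$ over all nonflat ALF manifolds of dimension $m+1$ with $\Ric\geq0$. This example and Theorem \ref{gap} show that
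$$
c\,m\leq\mu_m^{\frac1{m-2}}\leq C\,m\qquad\text{for all }m\geq3 .
$$

\subsection{Multi-Taub-NUT metrics.}

Given distinct points $a_1,\dots,a_k\in\Rl^3$, the metric
$$
g=V\,d\xi^2+V^{-1}\eta^2,\qquad V=1+\frac L{4\pi}\sum_{j=1}^k\frac1{|\xi-a_j|},\qquad d\eta=*dV,
$$
is complete and Ricci flat. Its end has degree $k$ and its mass is $3kL/8\pi$. With Theorem \ref{degree}, the infimum of $\mu/L$ in degree $k\geq1$ lies between $k/4\pi$ and $3k/8\pi$. For $k=1$, the upper bound is also the value for the four-dimensional Schwarzschild metric.

\subsection{Reissner--Nordstr\"om metrics.}

For real $a$ and $b\neq0$, the metric
$$
g=F^{-1}dr^2+r^2g_{\Sph^2}+F\,dt^2,\qquad F=1-\frac{2a}r-\frac{b^2}{r^2},
$$
with a suitable period for $t$, is smooth, complete and scalar flat on $\Rl^2\times\Sph^2$. It is not flat. It agrees with a Schwarzschild expansion up to $\OO(r^{-2})$, so $\mu=3a$, and $\mu/L$ takes all values near zero. Thus Ricci curvature cannot be replaced by scalar curvature in Theorem \ref{gap}, even among metrics of positive mass.

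\end{document}
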